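\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\nextpar}[1]{\medskip\noindent\textit{#1}.\ }
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\dO}{\dot O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\supp}{supp}

\title[Steady Euler flows of prescribed topology]{An h-principle for steady Euler flows of prescribed topology, up to the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas proved that every smooth solenoidal field on $\T^3$ is conjugate, by a volume-preserving homeomorphism, to a steady weak solution of the Euler equations with a small H\"older exponent. We reach every exponent below $1/3$, for the solution as well as for the homeomorphism and its inverse. The zero set of the field is arbitrary. Our solutions approximate the field in $H^{-1}$, and we compute the limits of their pressure, stress and energy flux. In this form the theorem is false for every exponent above $1/3$.
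\end{abstract}

\maketitle

\section{Introduction}

\subsection{Steady Euler flows, topology and h-principle}

This paper concerns the \textbf{steady Euler equations}
\begin{equation}\label{eq:euler}
\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0
\end{equation}
on $\T^3$. For smooth fields the first equation reads $\curl v\times v=-\nabla(p+|v|^2/2)$, so \eqref{eq:euler} also describes magnetohydrostatic equilibria. Taking the scalar product with $v$ gives \textbf{Bernoulli's law}
\begin{equation}\label{eq:bernoulli}
\dv\Big(\Big(\frac{|v|^2}2+p\Big)v\Big)=0 .
\end{equation}

\nextpar{Prescribed topology}
Can a given solenoidal field $B$ be rearranged into an equilibrium without cutting its field lines? The question goes back to Arnold \cite{Ar} and Moffatt \cite{Mo}, and Parker \cite{Pa} predicted that such equilibria are in general singular. In the smooth category there are indeed obstructions \cite{CV,EP}. The problem is therefore to find how regular the equilibrium can be made.

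We call a continuous field $v$ \textbf{conjugate} to $B$ through $Y$ if $Y$ is a volume-preserving homeomorphism of $\T^3$ and
\[
\gamma'=B(\gamma)\quad\Longrightarrow\quad (Y\circ\gamma)'=v(Y\circ\gamma).
\]
Thus $Y$ carries the flow of $B$, with its parametrization, to a flow of $v$. Uniqueness of the integral curves of $v$ is not part of the definition.

Choffrut and Sz\'ekelyhidi \cite{CS} proved an h-principle for bounded solutions of \eqref{eq:euler}, with no control on the topology. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP1} then showed that every smooth $B$ is conjugate to a weak solution of class $C^\alpha$, for a small $\alpha>0$. To our knowledge this is the best regularity obtained so far.

\nextpar{The Onsager exponent}
Weak solutions of class $C^\beta$ with $\beta>1/3$ still satisfy \eqref{eq:bernoulli}, see \cite{CET,DR}. For the time-dependent Euler equations, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} was brought up to this threshold by Isett \cite{Is}, and in two dimensions by Giri and Radu \cite{GR}. For time-dependent ideal magnetohydrodynamics, the topology-preserving approach gave the exponent $1/200$ in \cite{EPP2} and every exponent below $1/5$ in the work of Giardi and Sz\'ekelyhidi \cite{GS1}, who treat Onsager's conjecture for that system in \cite{GS2}. In \cite{GR,GS1} the waves are kept from interacting by switching them on at different times. A steady flow offers no time variable, and its streamlines need not have a global cross-section that could replace one.

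\nextpar{The method}
The form of our h-principle follows Choffrut \cite{Ch}: we start from a nontrivial subsolution and keep track of the moments of the solution. As in the two-dimensional part of \cite{Ch}, our waves come from stream functions. They now live on surfaces transverse to the streamlines. Moreover, every $B$ is a subsolution with stress
\begin{equation}\label{eq:sub}
|B|^2\Id-B\otimes B=|B|^2\Big(\Id-\frac B{|B|}\otimes\frac B{|B|}\Big)
\end{equation}
and pressure $-|B|^2$. This matrix is a generator of the cone studied in \cite{Ch}. It can be produced by oscillations orthogonal to $B$, which create no new zeros however large they are.

As in \cite{EPP1}, the field is perturbed by pushing it forward with diffeomorphisms. As in \cite{GS1}, these are flows of curls written in adapted charts. The exponent $1/3$ can be anticipated as follows. Let the background have frequency $\lambda$. Add a wave of amplitude $\delta^{1/2}$, with frequency $\kappa$ across the streamlines and $\nu$ along them. It leaves a linear error $\nu\delta^{1/2}/\kappa$. It also displaces the background by $\delta^{1/2}/\nu$, which by a parity argument costs only $\delta(\lambda\delta^{1/2}/\nu)^2$. The best $\nu$ makes both errors equal to $\delta(\lambda/\kappa)^{2/3}$, and this is Onsager's scaling.

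Two devices keep all other errors below this size. First, we confine the waves to disjoint thin bands, defined by local phases, and compensate by a small linear correction. This is a local, spatial form of the Newton step of \cite{GR}, which is in turn related to the temporal corrector of \cite{CL}. Second, we propagate anisotropic Gevrey bounds on derivatives of all orders. The iterates then never have to be mollified, an operation that would destroy their topology.

\subsection{Statement of results}

\begin{theorem}[h-principle]\label{thm}
Let $B$ be a smooth divergence-free field on $\T^3$ and let $0<\beta<\frac13$. There are a constant $C$ and sequences $v^n\in C^\beta(\T^3;\R^3)$, $p^n\in C^0(\T^3)$ and $Y^n\colon\T^3\to\T^3$ with the following properties.
\begin{enumerate}
\item Each $(v^n,p^n)$ is a weak solution of \eqref{eq:euler}, and $v^n$ is conjugate to $B$ through $Y^n$. The maps $Y^n$ and $(Y^n)^{-1}$ are of class $C^\beta$, fix the zeros of $B$, and converge uniformly to the identity. Moreover
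\[
C^{-1}|B|\le|v^n|\le C|B|,\qquad |p^n|\le C|B|^2 .
\]
\item $p^n\to-|B|^2$ uniformly and, weakly-$*$ in $L^\infty$,
\[
v^n\rightharpoonup B,\qquad v^n\otimes v^n\rightharpoonup|B|^2\Id,\qquad |v^n|^2v^n\rightharpoonup3|B|^2B .
\]
In particular $v^n\to B$ in $H^{-1}(\T^3)$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark}\quad
The proof shows that each $v^n$ is a uniform limit of push-forwards of $B$ by volume-preserving bi-Lipschitz maps. Hence, if $B$ has zero mean, $v^n$ has the same magnetic helicity $\int B\cdot\curl^{-1}B$.

\begin{corollary}[Localized equilibria]\label{cor:compact}
Let $B\in C_c^\infty(\R^3;\R^3)$ be divergence-free and $0<\beta<\frac13$. Then $B$ is conjugate to a weak solution $v\in C^\beta(\R^3)$ of \eqref{eq:euler} which has the same zero set as $B$ and a compactly supported pressure.
\end{corollary}

\begin{corollary}[Optimality]\label{cor:sharp}
Suppose $B\cdot\nabla|B|^2\not\equiv0$. Then $(v^n,p^n)$ violates \eqref{eq:bernoulli} for large $n$, and the conclusion of Theorem~\ref{thm} is false for every $\beta>\frac13$.
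\end{corollary}

Corollary~\ref{cor:sharp} uses part 2 of the theorem. We do not know whether part 1 alone can hold for all $B$ with some $\beta\ge\frac13$.

\section{Proof of Theorem~\ref{thm}, part 1}

\subsection{Notation}

After multiplying $B$ by a constant, we may assume $|B|\le1$ and $|\nabla B|\le1$. Set
\[
\rho=|B|,\qquad\Omega=\{\rho>0\}.
\]
Then $\rho$ is $1$-Lipschitz. The whole construction takes place in $\Omega$. We write $(\nabla v)_{kl}=\partial_lv^k$, $(\dv T)_k=\partial_lT_{kl}$ and $v\odot w=v\otimes w+w\otimes v$. A \textbf{deformation} is a volume-preserving diffeomorphism $Z$ of $\Omega$, and $Z_*v=(\nabla Z\,v)\circ Z^{-1}$. A \textbf{triple} $(v,p,R)$ is a smooth solution in $\Omega$ of
\[
\dv(v\otimes v+p\,\Id+R)=0,\qquad\dv v=0,\qquad R=R^\top .
\]

\nextpar{Degrees}
Near $x$ we measure lengths in units of $\rho(x)$. Accordingly each quantity has a \textbf{degree}. Cutoffs and phases have degree $0$. Velocities, displacements and maps have degree $1$. Stresses, pressures and vector potentials have degree $2$. Degrees add in products, and $\nabla$ lowers the degree by one. All our formulas are homogeneous under dilations. In a local estimate near $x_0$ we may therefore assume $\rho(x_0)=1$.

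\nextpar{Gevrey classes}
Fix a reference field $v$ with $\Gamma^{-1}\rho\le|v|\le\Gamma\rho$, and put $A=v\cdot\nabla$. A \textbf{level} is a pair $(\lambda,\omega)$ with $1\le\omega\le\lambda$. It defines the linear maps
\[
J_x(y,s)=\frac{\rho(x)}\lambda\,y+\frac s\omega\,v(x),\qquad(y,s)\in\R^3\times\R .
\]
Let $E_x$ be the image of the unit ball under $J_x$. We call $Q(x,r)=x+rE_x$ a \textbf{cell}. Let $|f|_n(x)$ be the norm of the $n$-th derivative of $f(x+J_x\,\cdot\,)$ at the origin. We write $f=O_C(a)$ if
\[
|f|_n\le C^{n+1}\,a\,\rho^{\deg f}\,(n!)^2\qquad\text{for all }n\ge0
\]
on the domain of $f$. We write $f=\dO_C(a)$ if this holds for all $n\ge1$. These are Gevrey versions of H\"ormander's symbol classes for a slowly varying metric \cite[\S18.4]{Ho}.

The level is \textbf{admissible} if $v=\dO(\omega/\lambda)$. The \textbf{isotropic level} $\Lambda$ is defined in the same way from $J_xy=\rho(x)y/\Lambda$. Up to constants it is the level $(\Lambda,\Lambda)$.

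A \textbf{profile} is a function $F(x,\theta)$ of an additional variable $\theta\in\R/2\pi\mathbb Z$. For profiles, the derivatives in $|F|_n$ are taken in $(y,s,\theta)$. We denote by $\langle F\rangle$ the mean in $\theta$. If $\langle F\rangle=0$, then $\partial_\theta^{-1}F$ is the primitive with zero mean.

\nextpar{Constants}
We drop the subscript $C$ when it depends only on $B$, on the integer $m$ fixed below, and on the constants in the hypotheses at hand. It never depends on the level, on the cell, or on the parameters $N,\delta,\eps,L,q$. The following rules are proved in the Appendix.

\begin{lemma}\label{lem:rules}
At an admissible level $(\lambda,\omega)$ the following hold, for functions and for profiles.
\begin{itemize}
\item[(a)] $O(a)\,O(a')=O(aa')$. If $f=O(a)$ and $f\ge C^{-1}a\rho^{\deg f}$, then $f^t=O(a^t)$ for each fixed $t\in\R$.
\item[(b)] Passing to a level with $\lambda'\ge\lambda$, $\omega'\ge\omega$ multiplies $|f|_n$ by at most $\max(\lambda/\lambda',\omega/\omega')^n$. Replacing $v$ by a reference field $v'$ with $|v'-v|\le C\rho\,\omega/\lambda$ changes only the constants.
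\item[(c)] $f=\dO(a)$ if and only if $\nabla f=O(\lambda a)$, $Af=O(\omega a)$ and, for a profile, $\partial_\theta f=O(a)$. In particular $\nabla v=O(\omega)$.
\item[(d)] If $F=O(a)$ is a profile and the phase $\theta(x)$ satisfies $\nabla\theta=O(\lambda)$, $A\theta=O(\omega)$, then $F(x,\theta(x))=O(a)$.
\item[(e)] Let $\Xi=\xi\cdot\nabla+\xi^\theta\partial_\theta$ with $\xi=O(\epsilon/\lambda)$, $\xi^\theta=O(\epsilon)$ and $\epsilon$ small, and let $|t|\le1$. The flow $\exp(t\Xi)$ displaces $x$ by $O(\epsilon/\lambda)$. If $f=O(a)$, then $f\circ\exp(t\Xi)=O(a)$. If $f=\dO(a)$, then $\Xi f=O(\epsilon a)$ and
\[
f\circ\exp(t\Xi)=f+t\,\Xi f+O(\epsilon^2a).
\]
\item[(f)] There is an absolute integer $d$ with the following property. For each small fixed $r>0$ there is a locally finite family of points $x_j\in\Omega$, each with a colour in $\{1,\dots,d\}$, such that the cells $Q(x_j,8r)$ of one colour are disjoint. There are cutoffs $\chi_j,\tilde\chi_j=O(1)$ with values in $[0,1]$, supported inside $Q(x_j,6r)$ and $Q(x_j,8r)$ respectively, such that $\sum_j\chi_j^2=1$ on $\Omega$ and $\tilde\chi_j=1$ on $Q(x_j,7r)$. The same holds at isotropic levels.
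\end{itemize}
\end{lemma}

At isotropic levels we use (f) with a fixed absolute $r\le10^{-3}$. We denote by $\psi_j=\chi_j^2$ the partition of unity so obtained at the isotropic level $1$, and by $\rho_j$ the value of $\rho$ at the centre of the $j$-th ball.

\nextpar{The fields $B^L$}
Since $B$ need not be of Gevrey class, we feed it into the iteration gradually, as in Moser's analytic smoothing \cite{Mos}. Write $B=\bar B+\curl\Theta_B$ with $\bar B$ constant. Let $\Pi_K$ be a smooth Fourier truncation to frequencies at most $K$. For $L\ge1$ define the divergence-free field
\[
B^L=\bar B+\curl\sum_j\psi_j\,\Pi_{L/\rho_j}\Theta_B\qquad\text{in }\Omega .
\]
For every fixed $n_*$ and all $L'\ge L$ we have
\begin{equation}\label{eq:BL}
|B^L-B|\le CL^{-n_*}\rho,\qquad B^{L'}-B^L=O(L^{-n_*}),\qquad B^{L'}=O(1),
\end{equation}
the last two at the isotropic level $L'$. Indeed, $\|\Theta_B-\Pi_K\Theta_B\|_{C^1}\le CK^{-n_*-2}$. This gives the first bound and, with Bernstein's inequality, the second. For the third, write $B^L$ on $\supp\psi_j$ as
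\[
\Pi_{L/\rho_j}B+\curl\sum_i\psi_i\,(\Pi_{L/\rho_i}-\Pi_{L/\rho_j})\Theta_B .
\]
The sum is estimated as before, and $|\nabla^n\Pi_KB|\le C^nK^{n-1}$ for $n\ge1$.

\subsection{The iterative scheme: Propositions~\ref{prop:start} and \ref{prop:step}}

The first proposition removes the large stress \eqref{eq:sub} up to a small error, at a polynomial cost in frequency. The second reduces a small error at a nearly optimal cost.

\begin{proposition}\label{prop:start}
There is a constant $c\ge1$ with the following property. For all large $L$ and small $\eps>0$ there are a triple $(v,p,R)$ and a deformation $Y$ such that $v=Y_*B^L$, $p=-|B^L|^2$,
\[
\rho/2\le|v|\le c\rho,\qquad|Y-\id|\le C\eps\rho,\qquad|\nabla Y^{\pm1}|\le C\eps^{-2d},
\]
and, at the isotropic level $L\eps^{-10d-1}$,
\[
v=O(1),\qquad R=O(\eps),\qquad Y^{-1}=\dO(1/L).
\]
\end{proposition}

\begin{proposition}\label{prop:step}
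Let $\Gamma\ge1$, let $m\ge d$ be an integer, and put $M=3m+2d+4$. Let $N$ be large in terms of $\Gamma$ and $m$, and suppose
\begin{equation}\label{eq:cond}
\omega=\delta^{1/2}\lambda N^{m+d},\qquad N^{2m+2}\le\omega\le\lambda,\qquad\log(\lambda N^M)\le N .
\end{equation}
Let $(v,p,R)$ be a triple with $\Gamma^{-1}\rho\le|v|\le\Gamma\rho$ such that $v=\dO_\Gamma(\omega/\lambda)$ and $R=O_\Gamma(\delta)$ at the level $(\lambda,\omega)$. Set $\lambda'=\lambda N^M$ and $\delta'=\delta N^{-2m}$.

Then there are a triple $(v',p',R')$ and a deformation $Z$ such that $v'=Z_*v$ and
\begin{gather}
|v'-v|\le C\delta^{1/2}\rho,\qquad|p'-p|\le C\delta\rho^2,\label{eq:incr}\\
|Z^{\pm1}-\id|\le\rho/\lambda,\qquad|\nabla Z^{\pm1}|\le N^{2m+3}.\label{eq:Z}
\end{gather}
Moreover, at the level $(\lambda',\delta^{1/2}\lambda')$ with reference field $v'$,
\begin{equation}\label{eq:new}
v'=\dO_1(\delta^{1/2}),\qquad R'=O_1(\delta'),\qquad f\circ Z^{-1}=\dO_1(aN^{-1/2}).
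\end{equation}
Here $f$ is any map such that $f=\dO_\Gamma(a)$ at the original level.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm}, part 1}\label{sec:part1}

We take both propositions for granted for now.

\nextpar{Setting parameters}
Choose $m\ge d$ with $\beta M<m$, which is possible because $\beta<\frac13$. For large $N_0$ put
\[
N_q=2^qN_0,\qquad\delta_0=N_0^{-2m-2d},\qquad L_0=N_0,\qquad\lambda_0=\ell_0=N_0\delta_0^{-10d-1},
\]
\[
\lambda_{q+1}=\lambda_qN_q^M,\quad\delta_{q+1}=\delta_qN_q^{-2m},\quad L_{q+1}=L_qN_q^{1/2},\quad\ell_{q+1}=\ell_qN_q^{2m+3},
\]
and $\omega_q=\delta_q^{1/2}\lambda_qN_q^{m+d}$. In Section~\ref{sec:param} we check that \eqref{eq:cond} holds for every $q$ and that, for some $n_*=n_*(m)$,
\begin{equation}\label{eq:nstar}
\lambda_{q+1}^2L_q^{-n_*}\le\delta_{q+1},\qquad\omega_{q+1}\ge\delta_q^{1/2}\lambda_{q+1}\ge\omega_q .
\end{equation}

\nextpar{The iterates}
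We construct triples $(v_q,p_q,R_q)$ and deformations $Y_q$ such that $v_q=(Y_q)_*B^{L_q}$,
\begin{equation}\label{eq:H1}
\rho/4\le|v_q|\le2c\rho,\qquad|Y_q-\id|\le\rho/2,\qquad|\nabla Y_q^{\pm1}|\le\ell_q,
\end{equation}
and, at the level $(\lambda_q,\omega_q)$ with reference field $v_q$,
\begin{equation}\label{eq:H2}
v_q=\dO_\Gamma(\omega_q/\lambda_q),\qquad R_q=O_\Gamma(\delta_q),\qquad Y_q^{-1}=\dO_\Gamma(1/L_q).
\end{equation}
Since $\omega_0=\lambda_0$, the case $q=0$ is Proposition~\ref{prop:start} with $L=L_0$ and $\eps=\delta_0$.

Given step $q$, Proposition~\ref{prop:step} provides $(v',p',R')$ and $Z$. Put
\[
Y_{q+1}=Z\circ Y_q,\qquad\Phi=Y_{q+1}^{-1},\qquad u=(Y_{q+1})_*(B^{L_{q+1}}-B^{L_q}),
\]
\[
v_{q+1}=v'+u,\qquad p_{q+1}=p',\qquad R_{q+1}=R'-v'\odot u-u\otimes u .
\]
This is a triple, and $v_{q+1}=(Y_{q+1})_*B^{L_{q+1}}$. We have $|Y_{q+1}-Y_q|\le2\rho/\lambda_q$. Summing these increments and those of the velocity shows that, for large $N_0$, the bounds \eqref{eq:H1} hold for $Y_{q+1}$ and for $v'$. In particular $\rho\circ\Phi$ is comparable to $\rho$.

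By \eqref{eq:nstar}, the bounds \eqref{eq:new} persist at the level $(\lambda_{q+1},\omega_{q+1})$. There $\Phi=\dO_1(1/L_{q+1})$ and $\nabla\Phi=O(\lambda_{q+1})$. By \eqref{eq:BL} and the stability of Gevrey bounds under composition (Lemma~\ref{lem:gevrey}),
\[
u=\operatorname{adj}(\nabla\Phi)\,(B^{L_{q+1}}-B^{L_q})\circ\Phi=O(\lambda_{q+1}^2L_q^{-n_*})=O(\delta_{q+1}).
\]
The constant here depends only on $B$, $m$ and $c$, and not on $\Gamma$. Since $\delta_{q+1}\le\omega_{q+1}/\lambda_{q+1}$, Lemma~\ref{lem:rules}(a),(b) give \eqref{eq:H2} at step $q+1$, provided $\Gamma$ was chosen large in terms of $B$, $m$ and $c$. The bound on $u$ also completes \eqref{eq:H1}.

\nextpar{Convergence to a weak solution}
Extend $v_q,p_q,R_q$ by zero outside $\Omega$. Then
\[
|v_{q+1}-v_q|\le C\delta_q^{1/2}\rho,\qquad\operatorname{Lip}(v_{q+1}-v_q)\le C\delta_q^{1/2}\lambda_{q+1}.
\]
Hence $\|v_{q+1}-v_q\|_{C^\beta}\le C\delta_q^{1/2}\lambda_{q+1}^\beta$. The ratio of consecutive bounds is $2^{\beta M}N_q^{\beta M-m}$, which tends to $0$. So $v_q\to v$ in $C^\beta$. Likewise $p_q\to p$ and $R_q\to0$ uniformly, and
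\begin{equation}\label{eq:close}
|v-v_0|\le C\delta_0^{1/2}\rho,\qquad|p-p_0|\le C\delta_0\rho^2 .
\end{equation}
Thus \eqref{eq:euler} holds weakly in $\Omega$. To pass to $\T^3$, multiply the test function by $g(\rho/t)$, where $g=0$ on $[0,1]$ and $g=1$ on $[2,\infty)$. Since $|v|\le C\rho$ and $|p|\le C\rho^2$, the error is at most a constant times the volume of $\{0<\rho\le2t\}$. This tends to $0$ with $t$.

\nextpar{The conjugacy}
Extended by the identity, $Y_q$ and $Y_q^{-1}$ are $\ell_q$-Lipschitz on $\T^3$. By \eqref{eq:Z}, $\|Y_{q+1}^{\pm1}-Y_q^{\pm1}\|_{C^0}\le\ell_q/\lambda_q$. Therefore
\[
\|Y_{q+1}^{\pm1}-Y_q^{\pm1}\|_{C^\beta}\le C\ell_{q+1}\lambda_q^{\beta-1}.
\]
This is summable, because $(1-\beta)M>M-m>2m+3$. The limits are mutually inverse volume-preserving maps $Y^{\pm1}\in C^\beta$, and $|Y-\id|\le C\delta_0\rho$. Finally, by \eqref{eq:BL} and \eqref{eq:nstar},
\[
|(Y_q)_*B-v_q|\le C\ell_qL_q^{-n_*}\le C\delta_{q+1},
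\]
so $(Y_q)_*B\to v$ uniformly. If $\gamma'=B(\gamma)$, then $Y_q\circ\gamma$ is an integral curve of $(Y_q)_*B$. Passing to the limit in the integral equation shows that $Y\circ\gamma$ is an integral curve of $v$.

The sequence $(v^n,p^n,Y^n)$ is obtained by letting $N_0\to\infty$. \qed

\subsection{Proof of Corollary~\ref{cor:compact}}

After a dilation, $\supp B$ lies in the interior of a period cube, and we apply Theorem~\ref{thm}. Where $B$ vanishes, $v^n$ and $p^n$ vanish and $Y^n$ is the identity. All three therefore extend to $\R^3$. \qed

\subsection{Proof of Corollary~\ref{cor:sharp}}

For any sequence satisfying part 2 of the theorem,
\[
\dv\Big(\Big(\frac{|v^n|^2}2+p^n\Big)v^n\Big)\longrightarrow\dv\Big(\frac32|B|^2B-|B|^2B\Big)=\frac12B\cdot\nabla|B|^2
\]
in distributions. So \eqref{eq:bernoulli} fails for large $n$. On the other hand, by \cite{CET,DR}, every weak solution with $p\in C^0$ and $v\in C^\beta$, $\beta>\frac13$, satisfies \eqref{eq:bernoulli}. \qed

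\section{Construction of the iterates}

Throughout this section $v$ is divergence-free and $(\lambda,\omega)$ is admissible.

\subsection{Deformations and vector potentials}

For a vector potential $\Theta$ put $\Lie\Theta=A\Theta+(\nabla v)^\top\Theta$. This is the Lie derivative of $\Theta$ as a $1$-form, so that
\[
[v,\curl\Theta]=\curl\Lie\Theta,\qquad\text{where }[v,w]=v\cdot\nabla w-w\cdot\nabla v .
\]
Let $X^t$ be the flow of $\curl\Theta$. Since $\frac d{dt}X^t_*v=X^t_*[v,\curl\Theta]$, we have
\begin{equation}\label{eq:push}
X^1_*v=v+\curl\int_0^1(\nabla X^{-t})^\top(\Lie\Theta)\circ X^{-t}\,dt .
\end{equation}
Suppose that $\Theta=H\nabla\sigma$ with $A\sigma=1$. Then $\Lie\Theta=(AH)\nabla\sigma$, and $X^t$ preserves $\sigma$. Formula \eqref{eq:push} becomes
\begin{equation}\label{eq:pushH}
X^1_*v=v+\curl(H_1\nabla\sigma),\qquad H_1=\int_0^1(AH)\circ X^{-t}\,dt .
\end{equation}
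Thus $H$ and $H_1$ are stream functions on the level surfaces of $\sigma$.

Let $[\Theta]_{kl}=\epsilon_{kli}\Theta_i$, so that $[\Theta]n=n\times\Theta$ and $\dv[\Theta]=\curl\Theta$. For $w=\curl\Theta$ we have $\dv(v\odot w)=[v,w]+2w\cdot\nabla v$. Hence
\begin{equation}\label{eq:T}
\dv(v\odot\curl\Theta)=\dv\mathcal T(\Theta),\qquad\mathcal T(\Theta)=[\Lie\Theta]+2\nabla v\,[\Theta].
\end{equation}
Finally, if $\Psi$ is a symmetric tensor, then $(\inc\Psi)_{ij}=\epsilon_{ikl}\epsilon_{jk'l'}\partial_k\partial_{k'}\Psi_{ll'}$ is symmetric and divergence-free.

\subsection{The Geometric Lemma}

The directions available to our waves are the fields $\nabla\varphi\times\nabla\sigma$ below. They generate a neighbourhood of the identity matrix.

\begin{lemma}[Geometric Lemma]\label{lem:geo}
There is an absolute $c_0>0$ such that the following holds for small fixed $r$. On each cell $Q(x_0,9r)$ there are phases $\varphi_k,\sigma_k$, $k=1,\dots,6$, with
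\begin{equation}\label{eq:chart}
A\varphi_k=0,\qquad A\sigma_k=1,\qquad\nabla\varphi_k,\nabla\sigma_k=O(1),\qquad\rho^2|\zeta_k|\ge\tfrac12,
\end{equation}
where $\zeta_k=\nabla\varphi_k\times\nabla\sigma_k$. Furthermore, let $S=O(\delta)$ be symmetric and satisfy $|S-\varrho\,\Id|\le c_0\varrho$ for some function $\varrho\ge\delta\rho^2$. Then on the cell
\[
S=\sum_{k=1}^6\gamma_k^2\,\zeta_k\otimes\zeta_k,\qquad\gamma_k=O(\delta^{1/2}).
\]
\end{lemma}

\begin{proof}
Assume $\rho(x_0)=1$. Take an orthonormal basis $f_1,f_2,f_3$ with $f_3$ parallel to $v(x_0)$, and let $e_1,\dots,e_6$ be the vectors $(f_i\pm f_j)/\sqrt2$, $i<j$. Each makes an angle of at least $\pi/4$ with the line through $v(x_0)$. The matrices $e_k\otimes e_k$ form a basis of the symmetric matrices, and their sum is $2\,\Id$.

Fix $e=e_k$ and a unit vector $e'$ orthogonal to $e$ and $v(x_0)$. Use the coordinates
\[
x=x_0+\frac{y_1e+y_2e'}\lambda+\frac s\omega\,v(x_0).
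\]
Because $\omega\le\lambda$, their unit ball is comparable to $E_{x_0}$. In these coordinates $A/\omega=\partial_s+V$, where $V$ represents $(v-v(x_0))/\omega$. By admissibility, $V$ has uniform Gevrey bounds on a fixed ball, $V(0)=0$, and the $s$-component of $V$ is $O(\omega/\lambda)$.

Consider the map which sends $(y,s)$ to the position at time $s$ of the trajectory of $\partial_s+V$ starting at $(y,0)$. Its differential at $0$ is the identity, and its last component is $s+O(\omega/\lambda)$. By Lemma~\ref{lem:gevrey}, on a fixed ball it has an inverse $(\hat y_1,\hat y_2,\hat s)$ with uniform Gevrey bounds, and $\hat s=s+O(\omega/\lambda)$. Set
\[
\varphi_k=\det(e,e',v(x_0))\,\hat y_2/\lambda,\qquad\sigma_k=\hat s/\omega=s/\omega+O(1/\lambda).
\]
The function $s/\omega$ is affine in $x$ with bounded gradient. This gives the first three claims in \eqref{eq:chart}. Also $\zeta_k(x_0)=e_k$, so $|\zeta_k-e_k|\le Cr$ on the cell.

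For small $r$ the matrices $\zeta_k\otimes\zeta_k$ therefore form a basis, and the coefficients of $S$ in it are $O(\delta)$. For small $c_0$ and $r$ they are at least $\varrho/4$. We take square roots using Lemma~\ref{lem:rules}(a).
\end{proof}

\subsection{The operator $\mathcal R$}

The tensor in \eqref{eq:T} is not symmetric. We have to symmetrize it without spreading errors towards the zeros of $B$.

\begin{definition}
A symmetric tensor $S$ is \textbf{$a$-negligible} if
\[
\dv S=\dv T\quad\text{and}\quad S=T'+\sum_l\partial_lU_l,\qquad\text{with }T,T',U_l=O(a).
\]
\end{definition}

This property is stable under sums and under raising the level. Symmetric tensors that are $O(a)$ are $a$-negligible. So is $\inc\Psi$ if $\nabla\Psi=O(a)$. By \eqref{eq:T} and the product rule,
\begin{equation}\label{eq:negl}
v\odot\curl\Theta\ \text{ is $a$-negligible if }\ \Theta,\ \Lie\Theta,\ \nabla v\otimes\Theta=O(a).
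\end{equation}
In particular \eqref{eq:negl} applies when $\Theta=O(a/\omega)$.

\begin{lemma}\label{lem:R}
If $S$ is $a$-negligible and $\lambda\ge2$, there is a symmetric tensor $\mathcal RS=O(a\log\lambda)$ with $\dv\mathcal RS=\dv S$ in $\Omega$.
\end{lemma}

\begin{proof}
We localize the antidivergence of \cite{DS}. Fix $j$ and assume $\rho_j=1$. Let $\chi$ be a Gevrey cutoff, equal to $1$ near $0$ and supported in the ball of radius $r$, with the $r$ used to define $\psi_j$. Put $G=-\chi/(4\pi|x|)$. Then $\Delta G*f=f-k*f$ with a compactly supported Gevrey function $k$. Set
\[
u_j=G*\dv(\psi_jS),\qquad\mathcal R_jS=\nabla u_j+(\nabla u_j)^\top-(\dv u_j)\,\Id+k*(\psi_jS).
\]
This tensor is symmetric and has the same divergence as $\psi_jS$. The supports have bounded overlap, so it suffices to estimate $\mathcal R_jS$ and put $\mathcal RS=\sum_j\mathcal R_jS$.

Since $\dv(\psi_jS)=\psi_j\dv T+S\nabla\psi_j$, both $\psi_jS$ and $\dv(\psi_jS)$ have the form $f_0+\sum_l\partial_lf_l$. Here $f_0,f_l=O(a)$ are supported in $\supp\psi_j$. We thus need to bound $k*f$, $\nabla k*f$, $\nabla G*f$ and $\nabla^2G*f$ for such $f$.

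Let $K$ be a fixed Gevrey function supported in the ball of radius $r$, and let $K_t=t^{-3}K(\cdot/t)$. We claim that $K_t*f=O(a)$, uniformly in $0<t\le1$. For small $(y,s)$, a change of variables shows that $(K_t*f)(x+J_x(y,s))$ equals
\[
\int K_t\Big(x-x'+s\frac{v(x)-v(x')}\omega\Big)\det\Big(\Id+s\frac{\nabla v(x')}\omega\Big)f\Big(x'+\frac{\rho(x)}\lambda y+\frac s\omega v(x')\Big)dx' .
\]
Recall that $|\nabla v|\le C\omega$. At $(y,s)=0$, the $n$-th derivative of the first factor is therefore at most $C^{n+1}(n!)^2t^{-3}$, and it vanishes for $|x-x'|>t$. The second factor is a polynomial in $s$ with bounded coefficients. The $n$-th derivative of the third is at most $C^n|f|_n(x')$. The Leibniz rule proves the claim.

The claim covers $k$ and $\nabla k$. Next, $G=\sum_tt^2K_t$ with $K(x)=-(\chi(x)-\chi(2x))/(4\pi|x|)$ and $t=1,\frac12,\frac14,\dots$. Hence $\nabla G*f=\sum_tt\,(\nabla K)_t*f=O(a)$, and
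\[
\nabla^2G*f=\sum_{t\ge1/\lambda}(\nabla^2K)_t*f+\sum_{t<1/\lambda}t^2K_t*\nabla^2f=O(a\log\lambda).\qedhere
\]
\end{proof}

\subsection{The linear correction}

A stress which oscillates with zero mean can be balanced by a pressure and a small displacement.

\begin{lemma}\label{lem:lin}
Let $\varphi,\sigma$ satisfy \eqref{eq:chart} on a cell, let $\omega\ge N^{2m+2}$, and put $\theta(x)=N(\lambda\varphi+\omega\sigma)$. Let $F=O(\delta)$ be a symmetric profile with $\langle F\rangle=0$, supported inside the cell. Then there are $\Theta$ and $\pi$, supported inside the cell, such that at the level $(N\lambda,N\omega)$
\[
\Theta=O\big(\delta/(N\omega)^2\big),\qquad\pi=O(\delta),
\]
and $S=F(x,\theta(x))+\pi\,\Id+v\odot\curl\Lie\Theta$ is $\delta N^{-2m-2}$-negligible.
\end{lemma}

\begin{proof}
We compute with profiles at the level $(\lambda,\omega)$. At the end we substitute $\theta(x)$, using Lemma~\ref{lem:rules}(d) at the admissible level $(N\lambda,N\omega)$.

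Put $n=\nabla\theta=O(N\lambda)$. Since $n\times\nabla\sigma=N\lambda\,\nabla\varphi\times\nabla\sigma$, we have $\rho|n|\ge N\lambda/C$. On profiles, $\nabla$ acts as $\nabla_x+n\,\partial_\theta$ and $A$ acts as $A+N\omega\,\partial_\theta$. The coefficients do not depend on $\theta$. So all operations below preserve zero means, as well as supports in $x$.

Let $T=O(a)$ be any matrix profile with zero mean. Define
\[
\pi_T=-\frac{n\cdot Tn}{|n|^2},\qquad W=\frac{n\times Tn}{|n|^2},\qquad\Theta_T=(N\omega)^{-2}\partial_\theta^{-2}W .
\]
Then $\mathcal T(\Lie\Theta_T)=[W]+O(a/N)$ and $(T+\pi_T\Id+[W])n=0$. Each row $z$ of $T+\pi_T\Id+[W]$ is thus orthogonal to $n$, and
\[
z=\curl\frac{\partial_\theta^{-1}z\times n}{|n|^2}-\curl_x\frac{\partial_\theta^{-1}z\times n}{|n|^2}.
\]
The first term is divergence-free, and the second is $O(a/N)$. Consequently
\[
\dv\big(T+\pi_T\Id+v\odot\curl\Lie\Theta_T\big)=\dv T_1,\qquad T_1=O(a/N),\quad\langle T_1\rangle=0 .
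\]
Start from $T=F$, perform this step $2m+2$ times, and let $\Theta$ and $\pi$ be the sums of the resulting terms. Then $\dv S$ is the divergence of a tensor of size $O(\delta N^{-2m-2})$.

It remains to decompose $S$ itself. By the product rule, $S=F'+\sum_l\partial_lU_l$, where $U_l=O(\delta/\omega)$ and $F'=O(\delta)$ is a profile with zero mean. Any profile $f=O(a)$ with zero mean satisfies
\[
f=\dv\frac{n\,\partial_\theta^{-1}f}{|n|^2}-\dv_x\frac{n\,\partial_\theta^{-1}f}{|n|^2}.
\]
The first term is the divergence of a field of size $O(a/\lambda)$. The second is $O(a/N)$ and has zero mean. We apply this $2m+2$ times to the entries of $F'$ and use $\lambda\ge\omega\ge N^{2m+2}$.
\end{proof}

\subsection{The maps $Z$, $v'$, $p'$ and $R'$}\label{sec:maps}

Assume now the hypotheses of Proposition~\ref{prop:step}. For $\alpha=0,\dots,d$ we refer to
\[
(\lambda_{(\alpha)},\omega_{(\alpha)})=(N^\alpha\lambda,N^\alpha\omega)
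\]
as \textbf{level $\alpha$}. These levels are admissible. We also set
\[
\nu=N\omega_{(d)},\qquad\kappa=\lambda'/N .
\]

\nextpar{Decomposition of the stress}
Let $\varrho=C_1\delta|v|^2$, with $C_1=C_1(\Gamma)$ so large that Lemma~\ref{lem:geo} applies to $S_0=R+\varrho\,\Id$. Take the partition of Lemma~\ref{lem:rules}(f) at level $0$, and apply Lemma~\ref{lem:geo} at each $x_j$. With indices $I=(j,k)$, $1\le k\le6$, we obtain
\[
S_0=\sum_I(b_I^0)^2\,\zeta_I\otimes\zeta_I,\qquad b_I^0=\chi_j\gamma_{jk}=O(\delta^{1/2}).
\]
The colour of $I$ is by definition that of $j$.

\nextpar{Separation of the supports}
Fix Gevrey functions $g_1,\dots,g_6$ on the circle with $\langle g_k^2\rangle=1$ and disjoint supports in $(-1,1)$. Fix a Gevrey cutoff $0\le\tilde g\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $j$ of colour $\alpha$ put
\[
\theta_j=\lambda_{(\alpha)}\varphi_{j1}+\omega_{(\alpha)}\sigma_{j1},\qquad G_j(x,\theta)=\frac{1-\tilde\chi_j(x)\tilde g(\theta)}{\langle(1-\tilde\chi_j(x)\tilde g)^2\rangle^{1/2}}.
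\]
Let $G^\alpha(x)=G_j(x,\theta_j(x))$ on the cells $Q(x_j,8r)$ of colour $\alpha$, and $G^\alpha=1$ elsewhere. For $\alpha=1,\dots,d$ and $I=(j,k)$ define
\[
b_I^\alpha=\begin{cases}b_I^{\alpha-1}&\text{if the colour of $I$ is less than }\alpha,\\ g_k(\theta_j)\,b_I^{\alpha-1}&\text{if it equals }\alpha,\\ G^\alpha\,b_I^{\alpha-1}&\text{if it is greater than }\alpha.\end{cases}
\]
By Lemma~\ref{lem:rules}(d), $b_I^\alpha=O(\delta^{1/2})$ at level $\alpha$. The functions $b_I^d$ have pairwise disjoint supports. For indices of one colour this is clear. For different colours it holds because $G^\alpha$ vanishes near $\supp b_I^\alpha$ whenever $I$ has colour $\alpha$.

Put $S_\alpha=\sum_I(b_I^\alpha)^2\zeta_I\otimes\zeta_I$. Since $\langle g_k^2\rangle=\langle G_j^2\rangle=1$,
\[
S_\alpha-S_{\alpha-1}=\sum_{j\text{ of colour }\alpha}F_j(x,\theta_j(x)),
\]
where $F_j$ is supported in $Q(x_j,8r)$, has zero mean, and is $O(\delta)$ at level $\alpha-1$. Apply Lemma~\ref{lem:lin} to each $F_j$ at that level, and sum over all cells and colours. We obtain $\Theta$ and $\pi$ such that, at level $d$,
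\begin{equation}\label{eq:Theta}
\pi=O(\delta),\qquad\Lie\Theta=O\Big(\frac\delta{N\omega}\Big),\qquad\curl\Theta=O\Big(\frac{\delta\lambda}{N\omega^2}\Big),
\end{equation}
and such that
\begin{equation}\label{eq:D1}
D_1=S_d-S_0+\pi\,\Id+v\odot\curl\Lie\Theta\quad\text{is $\delta N^{-2m-2}$-negligible.}
\end{equation}
In \eqref{eq:Theta}, the part of colour $\alpha$ is differentiated at level $\alpha$ before passing to level $d$.

\nextpar{The first deformation}
Let $X$ be the time-one flow of $\curl\Theta$. Put $\bar v=X_*v$ and $\bar A=\bar v\cdot\nabla$. Let $\bar b_I,\bar\varphi_I,\bar\sigma_I$ be the compositions of $b_I^d,\varphi_I,\sigma_I$ with $X^{-1}$. Then $\bar A\bar\varphi_I=0$, $\bar A\bar\sigma_I=1$, and $\bar\zeta_I=\nabla\bar\varphi_I\times\nabla\bar\sigma_I$ equals $X_*\zeta_I$. Hence
\begin{equation}\label{eq:Sbar}
\bar S=\sum_I\bar b_I^2\,\bar\zeta_I\otimes\bar\zeta_I=\big(\nabla X\,S_d\,(\nabla X)^\top\big)\circ X^{-1}.
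\end{equation}

\nextpar{The waves}
Define the phases and profiles
\[
\vartheta_I=\kappa\bar\varphi_I+\nu\bar\sigma_I,\qquad h_I=\sum_{i=0}^{2m+1}(-\bar A)^i(\nu\partial_\theta)^{-i-1}\big(\sqrt2\,\bar b_I\sin\theta\big).
\]
Let $\bar X$ be the time-one flow of
\begin{equation}\label{eq:xi}
\sum_I\curl\big(\kappa^{-1}h_I(x,\vartheta_I)\nabla\bar\sigma_I\big).
\end{equation}

\nextpar{The new triple}
Set $Z=\bar X\circ X$ and
\[
v'=Z_*v,\qquad p'=p+\pi-\varrho,\qquad R'=-\mathcal RD,
\]
where $D=v'\otimes v'-v\otimes v+\pi\,\Id-S_0$. Since $S_0=R+\varrho\,\Id$ and $\dv\mathcal RD=\dv D$, this is a triple.

\section{Proof of Proposition~\ref{prop:step}}

\subsection{Conditions on the parameters}

Put $\delta_*=\delta N^{-2m-2}$ and $\hat\omega=\delta^{1/2}\kappa$. We call $(\kappa,\hat\omega)$ the \textbf{top level}. Since $\kappa=\lambda N^{3m+2d+3}$ and $\nu=\delta^{1/2}\lambda N^{m+2d+1}$, we have
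\begin{equation}\label{eq:num}
\begin{gathered}
\epsilon_1:=\frac{\lambda_{(d)}\delta\lambda}{N\omega^2}=N^{-2m-d-1},\qquad\epsilon_2:=\frac{\lambda_{(d)}\delta^{1/2}}\nu=N^{-m-d-1},\\
\frac{\nu\delta^{1/2}}\kappa=\delta_*,\qquad\frac{\delta\lambda_{(d)}}\kappa\le\delta_*,\qquad\frac{\hat\omega}\nu=N^{2m+2}.
\end{gathered}
\end{equation}
We split $D=D_1+D_2+D_3$, with $D_1$ as in \eqref{eq:D1} and
\[
D_2=\bar v\otimes\bar v-v\otimes v-v\odot\curl\Lie\Theta+\bar S-S_d,\qquad D_3=v'\otimes v'-\bar v\otimes\bar v-\bar S .
\]
We show that $D_2$ and $D_3$ are also $\delta_*$-negligible.

\subsection{Estimates on the first deformation}

We work at level $d$. By \eqref{eq:Theta}, $\curl\Theta=O(\epsilon_1/\lambda_{(d)})$. So Lemma~\ref{lem:rules}(e) applies to its flow, and $\nabla X^t=\Id+O(\epsilon_1)$ for $|t|\le1$. Formula \eqref{eq:push} gives
\[
\bar v=v+\curl(\Lie\Theta+\Theta'),\qquad\Theta'=O\Big(\frac{\epsilon_1\delta}{N\omega}\Big)=O\Big(\frac{\delta_*}{\omega_{(d)}}\Big).
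\]
In particular $\bar v-v=O(\lambda_{(d)}\delta/(N\omega))=O(\delta_*^{1/2})$. By \eqref{eq:Sbar}, $\bar S-S_d=O(\epsilon_1\delta)$. Therefore
\[
D_2=v\odot\curl\Theta'+(\bar v-v)\otimes(\bar v-v)+\bar S-S_d
\]
is $\delta_*$-negligible, by \eqref{eq:negl}.

Since $\delta_*^{1/2}\le N^{-1}\omega/\lambda$, we may take $\bar v$ as the reference field from now on. Level $d$ remains admissible, and at this level
\[
\nabla\bar v=O(\omega_{(d)}),\qquad\nabla\bar\varphi_I,\nabla\bar\sigma_I=O(1),\qquad\bar b_I=O(\delta^{1/2}).
\]
The top level is admissible too. Indeed, by Lemma~\ref{lem:rules}(b) and $m\ge d$, at that level $\bar v=\dO(N^{-2m-3}\omega/\lambda)=\dO(\delta^{1/2})$.

\subsection{Estimates on the waves}

The summands of \eqref{eq:xi} have disjoint supports, so we treat one of them and drop the index $I$. Profiles are estimated at level $d$. We have $\nabla\vartheta=O(\kappa)$ and $\bar A\vartheta=\nu\le\hat\omega$. By Lemma~\ref{lem:rules}(d), substituting $\theta=\vartheta(x)$ turns these estimates into estimates of the same size at the top level.

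\nextpar{The flow}
Since $\nabla\vartheta\times\nabla\bar\sigma=\kappa\bar\zeta$, the field \eqref{eq:xi} has the profile
\[
\xi=\partial_\theta h\,\bar\zeta+\kappa^{-1}\nabla_xh\times\nabla\bar\sigma,\qquad\text{and}\qquad\xi\cdot\nabla\vartheta=-\bar\zeta\cdot\nabla_xh .
\]
The factor $\kappa$ has cancelled in the second identity. Put $\Xi=\xi\cdot\nabla_x-(\bar\zeta\cdot\nabla_xh)\,\partial_\theta$. This field is tangent to the graph $\theta=\vartheta(x)$, where its flow is that of \eqref{eq:xi}. It vanishes for $x\notin\supp\bar b$. Because
\[
h=O(\delta^{1/2}/\nu)=O(\epsilon_2/\lambda_{(d)}),
\]
Lemma~\ref{lem:rules}(e) applies to $\Xi$ with $\epsilon=\epsilon_2$.

\nextpar{The perturbation}
On profiles, $\bar A$ acts as $\hat A=\bar A+\nu\partial_\theta$. By \eqref{eq:pushH}, $w=v'-\bar v$ is given by
\begin{equation}\label{eq:w}
w=\curl(\kappa^{-1}h_1\nabla\bar\sigma)=\partial_\theta h_1\,\bar\zeta+\kappa^{-1}\nabla_xh_1\times\nabla\bar\sigma,
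\end{equation}
where
\[
h_1=\int_0^1(\hat Ah)\circ\exp(-t\Xi)\,dt=\hat Ah-\tfrac12\Xi\hat Ah+O(\epsilon_2^2\delta^{1/2}).
\]
The sum defining $h$ telescopes under $\hat A$, so that
\[
\hat Ah=\sqrt2\,\bar b\sin\theta+O(\delta^{1/2}N^{-2m-2}).
\]
In particular $h_1$ and $w$ are $O(\delta^{1/2})$. Under a shift of $\theta$ by half a period, $\hat Ah$ and the coefficients of $\Xi$ change sign, and so $\Xi\hat Ah$ does not. Hence $\langle\partial_\theta\hat Ah\;\partial_\theta\Xi\hat Ah\rangle=0$, and
\begin{equation}\label{eq:mean}
\langle(\partial_\theta h_1)^2\rangle=\bar b^2+O(\delta N^{-2m-2}+\epsilon_2^2\delta)=\bar b^2+O(\delta_*).
\end{equation}

\nextpar{The linear term}
The potential $\kappa^{-1}h_1\nabla\bar\sigma$ is $O(\delta^{1/2}/\kappa)$. Its Lie derivative along $\bar v$ is $\kappa^{-1}(\hat Ah_1)\nabla\bar\sigma=O(\nu\delta^{1/2}/\kappa)$. Also $\nabla\bar v=O(\nu)$. By \eqref{eq:negl} and \eqref{eq:num}, $\bar v\odot w$ is $\delta_*$-negligible.

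\nextpar{The quadratic term}
Let $F=(\partial_\theta h_1)^2-\langle(\partial_\theta h_1)^2\rangle$. By \eqref{eq:num}, \eqref{eq:w} and \eqref{eq:mean},
\[
w\otimes w=\bar b^2\,\bar\zeta\otimes\bar\zeta+F\,\bar\zeta\otimes\bar\zeta+O(\delta_*).
\]
Put $\Psi=\kappa^{-2}(\partial_\theta^{-2}F)(x,\vartheta)\,\nabla\bar\sigma\otimes\nabla\bar\sigma$. Then $\nabla\Psi=O(\delta/\kappa)$ and
\[
\inc\Psi=F\,\bar\zeta\otimes\bar\zeta+O(\delta\lambda_{(d)}/\kappa),
\]
the main term being the one in which both derivatives act through $\theta$. So $F\,\bar\zeta\otimes\bar\zeta$ is $\delta_*$-negligible. Summing over $I$, we conclude that $D_3$ is $\delta_*$-negligible.

\subsection{Proof of Proposition~\ref{prop:step}}

At the top level, Lemma~\ref{lem:R} and \eqref{eq:cond} give
\[
R'=O(\delta_*\log\kappa)=O(\delta'/N),\qquad v'=\bar v+w=\dO(\delta^{1/2}).
\]
Let $f=\dO_\Gamma(a)$ at level $0$. Two applications of Lemma~\ref{lem:rules}(e), first to $\curl\Theta$ and then to $\Xi$, give $f\circ Z^{-1}=f+O(a)$. So $f\circ Z^{-1}=\dO(a)$ at the top level.

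Since $|w|\le C\rho\,\hat\omega/\kappa$, these three bounds also hold with reference field $v'$. Passing to the level $(N\kappa,N\hat\omega)=(\lambda',\delta^{1/2}\lambda')$ multiplies $|\cdot|_n$ by $N^{-n}$. For $N\ge C^4$ and $n\ge1$ we have $C^{n+1}N^{-n}\le N^{-1/2}$. For $R'$ and $n=0$ we use the extra factor $1/N$. This proves \eqref{eq:new}.

The bounds \eqref{eq:incr} follow from those on $\bar v-v$, $w$, $\pi$ and $\varrho$. Finally, $X^{\pm1}-\id=O(\epsilon_1/\lambda_{(d)})$ at level $d$, and $\bar X^{\pm1}-\id=O(\delta^{1/2}/\nu)$ at the top level. Hence $|Z^{\pm1}-\id|\le\rho/\lambda$ and $|\nabla Z^{\pm1}|\le C\hat\omega/\nu\le N^{2m+3}$, which is \eqref{eq:Z}. \qed

\section{Proof of Proposition~\ref{prop:start} and of Theorem~\ref{thm}, part 2}

The stress \eqref{eq:sub} is too large for the linear correction. We remove it one direction at a time, in the manner of \cite{IV,EPP1}, by plane waves whose wave vectors are almost orthogonal to the field. All levels in this section are isotropic.

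\begin{lemma}\label{lem:plane}
Let $v=O(1)$ be divergence-free and let $b=\sum_jb_je_j=O(1)$, both at level $\Lambda\ge1$. Here the $e_j$ are constant unit vectors and the $b_j$ are supported in a locally finite family of disjoint balls $\{|x-x_j|\le\rho(x_j)/100\}$, or in disjoint smaller balls. Assume $|v\times e_j|\ge\rho/2$ on $\supp b_j$.

For small $\eps$ there are a deformation $Z$, a field $w=O(1)$ which is a pointwise multiple of $b$, and a symmetric tensor $S=O(\eps)$ such that $v'=Z_*v$ satisfies
\[
v'=v+w+O(\eps),\qquad\dv(v'\otimes v'-v\otimes v-b\otimes b-S)=0 .
\]
These estimates hold at level $\kappa=\Lambda\eps^{-5}$. Moreover $|Z-\id|\le C\eps\rho$ and $|\nabla Z^{\pm1}|\le C/\eps$. If $f=\dO(a)$ at level $\Lambda$, then $f\circ Z^{-1}=\dO(a)$ at level $\kappa$. Finally, for every polynomial $P$ of degree at most $3$ and every $\phi\in C_c^1(\Omega)$,
\begin{equation}\label{eq:moments}
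\Big|\int\phi\,\big(P(v')-P(v)-\tfrac12D^2P(v)[b,b]\big)\Big|\le C_P\,\eps\,\big(\|\phi\|_{C^0}+\Lambda^{-1}\|\rho\nabla\phi\|_{C^0}\big).
\end{equation}
\end{lemma}

\begin{proof}
We work on one support, assume $\rho(x_j)=1$, and write $e=e_j$. Let $\Lambda_1=\Lambda\eps^{-2}$. Take the partition $\sum_l\chi_l^2=1$ at level $\Lambda_1$, with centres $y_l$ and colours $\alpha(l)$. On $\supp\chi_l$ we have $v-v(y_l)=O(\eps^2)$ at that level.

If $\supp\chi_l$ meets $\supp b_j$, the transversality assumption provides a unit vector $n_l\perp e$ with $n_l\cdot v(y_l)=\eps$. Put $k_l=3^{\alpha(l)}\kappa\,n_l$ and
\[
w=\sqrt2\,b_j\sum_l\chi_l\cos(k_l\cdot x)\,e,\qquad\xi=\curl\sum_l\frac{\sqrt2\,b_j\chi_l\cos(k_l\cdot x)}{\eps|k_l|^2}\,n_l\times e .
\]
Let $Z^t$ be the flow of $\xi$, and $Z=Z^1$.

\nextpar{The flow}
Use the linear coordinates $(\Lambda_1\,x\cdot e,\ \kappa\,x_\perp)$, where $x_\perp$ is the part of $x$ orthogonal to $e$. Write $\tilde O(a)$ for Gevrey bounds of size $a$ in these coordinates. They imply $O(a)$ at level $\kappa$. Since $k_l\perp e$, the functions $v$, $b_j$, $\chi_l$, $\cos(k_l\cdot x)$ and $\sin(k_l\cdot x)$ are $\tilde O(1)$. We have $\Lambda_1/(\eps\kappa)=\eps^2$ and
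\[
\xi=\sqrt2\,b_j\sum_l\frac{\chi_l\sin(k_l\cdot x)}{\eps|k_l|}\,e+\tilde O(\eps^2/\kappa).
\]
So the components of $\xi$ in the new coordinates are $\tilde O(\eps^2)$. By Lemma~\ref{lem:gevrey}, $Z^t=\id+\tilde O(\eps^2)$ in these coordinates, and composition with $Z^t$ preserves the classes $\tilde O(a)$. Integrating $\xi$ and $\xi\cdot\nabla f$ along the flow gives the claims on $Z$ and on $f\circ Z^{-1}$.

Since $v\cdot n_l=\eps+O(\eps^2)$, we have $[v,\xi]=w+\tilde O(\eps)$ and $[v,\xi]_\perp=\tilde O(\eps^2)$. The components of $[v,\xi]$ in the new coordinates are therefore $\tilde O(\Lambda_1/\eps)$. Pushing forward by $Z^t$ changes them by $\tilde O(\eps\Lambda_1)$, so it changes the Cartesian components by $\tilde O(\eps)$. Thus
\[
v'=v+\int_0^1Z^t_*[v,\xi]\,dt=v+w+O(\eps).
\]

\nextpar{The stress}
Put $v_l=v(y_l)-\eps n_l$, which is orthogonal to $n_l$. Replacing $v$ by $v_l$ in the $l$-th term of $v\odot w$ costs $O(\eps)$. After this replacement, $v\odot w+w\otimes w-b\otimes b$ is a sum, with bounded overlap, of terms $g\cos(k\cdot x)\,S_k$. Here $g=O(1)$ at level $\Lambda_1$, $|k|\ge\kappa$, and $S_k$ is a constant symmetric matrix with $S_kk=0$. Let $J$ be the matrix of $y\mapsto k\times y/|k|$. Then $JJ^\top S_kJJ^\top=S_k$, and so
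\[
g\cos(k\cdot x)\,S_k=-\inc\big(|k|^{-2}g\cos(k\cdot x)\,J^\top S_kJ\big)+O(\Lambda_1/\kappa).
\]
Collecting the remainders gives $S$.

\nextpar{The moments}
Overlapping cutoffs have different colours. Hence a sum of at most three vectors $\pm k_l$ from overlapping cutoffs has length at least $\kappa$, unless it is $k_l-k_l$. It follows that $P(v+w)-P(v)-\frac12D^2P(v)[b,b]$ is a sum, with bounded overlap, of terms $g\cos(k\cdot x)$ with $|g|\le C_P$, $|\nabla g|\le C_P\Lambda_1$ and $|k|\ge\kappa$. One integration by parts gives \eqref{eq:moments}.
\end{proof}

\nextpar{Proof of Proposition~\ref{prop:start}}
Take the partition $\sum_j\chi_j^2=1$ at level $\Lambda=L/\eps$, with centres $x_j$. Let $e_{j1},e_{j2}$ be an orthonormal basis of $B^L(x_j)^\perp$. For each colour $\alpha$ and $k=1,2$, consider the field
\[
\sum_{j\text{ of colour }\alpha}\chi_j\,|B^L(x_j)|\,e_{jk}.
\]
Enumerate these fields as $b^{(1)},\dots,b^{(2d)}$. They are $O(1)$ at level $\Lambda$. By \eqref{eq:BL}, $B^L-B^L(x_j)=O(\eps)$ on $\supp\chi_j$, and hence
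\begin{equation}\label{eq:decomp}
\sum_ib^{(i)}\otimes b^{(i)}=|B^L|^2\Id-B^L\otimes B^L+O(\eps).
\end{equation}
Starting from $v^{(0)}=B^L$, we obtain $v^{(i)}$ by applying Lemma~\ref{lem:plane} to $v^{(i-1)}$ and $b^{(i)}$ at level $\Lambda\eps^{-5(i-1)}$.

We must check transversality at each step. On $\supp\chi_j$ we have $|e_{jk}\cdot B^L|\le C\eps\rho$. So the component of $v^{(i)}$ along $B^L$ differs from $|B^L|$ by at most $C\eps\rho$. For large $L$ and small $\eps$, this gives $|v^{(i)}|\ge\rho/2$ everywhere and $|v^{(i)}\times e_{jk}|\ge\rho/2$ on $\supp\chi_j$.

Let $v=v^{(2d)}$, and let $Y$ be the composition of the $2d$ deformations. Adding the identities of Lemma~\ref{lem:plane} and using \eqref{eq:decomp}, we find a symmetric $R=O(\eps)$ with
\[
\dv(v\otimes v-|B^L|^2\Id+R)=0 .
\]
The bounds on $Y$ follow from the lemma, starting from $\id=\dO(1/L)$. \qed

\nextpar{Proof of Theorem~\ref{thm}, part 2}
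Recall that in Section~\ref{sec:part1} we took $L=N_0\to\infty$ and $\eps=\delta_0\to0$. The limit of the pressure follows from \eqref{eq:BL} and \eqref{eq:close}. By \eqref{eq:close}, it is enough to compute the other limits for $v_0=v^{(2d)}$. These fields are uniformly bounded and vanish outside $\Omega$, so it suffices to test them against $\phi\in C_c^1(\Omega)$.

Summing \eqref{eq:moments} over the steps gives
\[
\int\phi\,\Big(P(v_0)-P(B^L)-\frac12\sum_iD^2P(v^{(i-1)})[b^{(i)},b^{(i)}]\Big)\longrightarrow0 .
\]
Here $v^{(i-1)}$ may be replaced by $B^L$. Indeed, $D^2P$ is affine, and we can apply \eqref{eq:moments} to the earlier steps with linear polynomials and the test functions $\phi\,b^{(i)}\otimes b^{(i)}$. With \eqref{eq:decomp} we conclude that
\[
P(v^n)\rightharpoonup P(B)+\tfrac12D^2P(B):(|B|^2\Id-B\otimes B).
\]
For $P(v)=v$, $v\otimes v$ and $|v|^2v$, the right-hand side is $B$, $|B|^2\Id$ and $3|B|^2B$ respectively. \qed

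\section{Fixing the parameters $m$, $n_*$, $\Gamma$ and $N_0$}\label{sec:param}

The integer $d$ is absolute, and $c$ depends only on $B$. The remaining parameters are chosen in the following order.

\begin{enumerate}
\item Choose $m\ge d$ with $\beta(3m+2d+4)<m$.
\item Choose $n_*$. The numbers $\lambda_0$ and $1/\delta_0$ are fixed powers of $L_0$. Moreover $\prod_{j<q}N_j\le L_q^2$ and $N_q\le L_q^2$. So $\lambda_{q+1}^2/\delta_{q+1}\le L_q^{n_*}$ for some $n_*$ depending only on $m$. This is the first inequality in \eqref{eq:nstar}. The others follow from $N_{q+1}\ge N_q$ and $\delta_q^{1/2}\lambda_{q+1}=\omega_qN_q^{2m+d+4}$.
\item Choose $\Gamma\ge4c$, large enough for \eqref{eq:H2} to hold at $q=0$ and after the addition of $u$. This depends only on $B$ and $m$.
\item Choose $N_0$ so large that Propositions~\ref{prop:start} and \ref{prop:step} apply and that the sums of the increments respect \eqref{eq:H1}. It remains to check \eqref{eq:cond}. We have $\omega_0=\lambda_0\ge N_0^{2m+2}$. At each step, $\omega_q$ grows by a factor of at least $N_q^{2m+d+4}$, while $\omega_q/\lambda_q$ is multiplied by $2^{m+d}N_q^{-m}<1$. Finally,
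\[
\log\lambda_{q+1}\le C(q+1)(q+\log N_0)\le2^qN_0
\]
for all $q$ if $N_0$ is large.
\end{enumerate}

\appendix

\section{Estimates in Gevrey classes}

The next lemma is classical, see \cite{Ko1,Ko2}. We include a proof because we need uniform constants.

\begin{lemma}\label{lem:gevrey}
Consider smooth maps between open subsets of Euclidean spaces which satisfy $|D^nf|\le C^{n+1}(n!)^2$ for all $n\ge1$. The following maps satisfy bounds of the same form, with a constant depending only on $C$ and the dimensions:
\begin{enumerate}
\item the composition of two such maps;
\item the inverse of such a map, if $|(Df)^{-1}|\le C$;
\item the flow of such a vector field, if $|f|\le C$, jointly in the initial point and the time $|t|\le1$.
\end{enumerate}
The hypotheses are needed only at the points involved, or along the trajectory.
\end{lemma}

\begin{proof}
In case (3) we pass to the time-one flow of $(x,t)\mapsto(tf(x),0)$. Fix $n$ and replace each map $f$ by $nf(\cdot/n)$. This rescaling commutes with the three operations. Since $k!\le n^{k-1}$ for $1\le k\le n$, the rescaled maps satisfy the analytic bounds $|D^kf|\le C^{k+1}k!$ in this range.

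The $n$-th derivative of the result depends only on these derivatives. We may therefore replace the maps by their Taylor polynomials of order $n$, centred at the relevant points or along the trajectory. These polynomials have uniformly bounded first and second derivatives on a complex ball of fixed radius. So the composition, inverse or flow is holomorphic with bounded oscillation on a smaller fixed ball, and Cauchy's inequality bounds its $n$-th derivative by $C_1^{n+1}n!$. Undoing the rescaling multiplies this by $n^{n-1}\le e^nn!$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rules}]
Rule (a) follows from the Leibniz formula and Lemma~\ref{lem:gevrey}(1).

For (b), the map $J'_x$ of the higher level is $J_x$ composed with a diagonal matrix of norm $\max(\lambda/\lambda',\omega/\omega')$. If instead $v$ is replaced by $v'$, then
\begin{equation}\label{eq:shear}
J'_x(y,s)=J_x\Big(y+\frac{\lambda s}{\omega\rho(x)}\big(v'(x)-v(x)\big),\,s\Big),
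\end{equation}
and this shear and its inverse are bounded.

For (c), assume $\rho(x)=1$ and put $\tilde f=f(x+J_x\,\cdot\,)$. Then
\[
\partial_y\tilde f=\frac{\nabla f}\lambda,\qquad\partial_s\tilde f=\frac{Af}\omega-\frac\lambda\omega\big(v-v(x)\big)\cdot\partial_y\tilde f .
\]
By admissibility, $\frac\lambda\omega(v-v(x))$ has Gevrey bounds of size $1$ at the origin. Both implications follow from the Leibniz formula and $((n+1)!)^2\le4^n(n!)^2$.

In (d), rule (c) gives $\theta=\dO(1)$, and we apply Lemma~\ref{lem:gevrey}(1).

Next we claim that, for a small fixed $r_0$,
\begin{equation}\label{eq:slow}
\tfrac12E_x\subset E_{x'}\subset2E_x\qquad\text{if }x'\in Q(x,r_0).
\end{equation}
As long as this holds along the segment from $x$ to $x'$, admissibility gives $|v(x')-v(x)|\le Cr_0\rho(x)\omega/\lambda$. Also $|\rho(x')-\rho(x)|\le Cr_0\rho(x)$. As in \eqref{eq:shear}, the two ellipsoids then agree up to a factor $1+Cr_0<2$, and the claim follows by continuity. On $Q(x,r_0)$, our classes are therefore ordinary Gevrey classes in linear coordinates which map $E_x$ to the unit ball.

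In these coordinates the field $\Xi$ of (e) has Gevrey bounds of size $\epsilon$. For small $\epsilon$, the trajectory from $x$ stays in $Q(x,r_0)$ for $|t|\le1$. By Lemma~\ref{lem:gevrey}, composition with the flow preserves $O(a)$. The other claims follow by integrating $\xi$ along the flow, and from Taylor's formula in $t$, since $\Xi f=O(\epsilon a)$ and $\Xi^2f=O(\epsilon^2a)$.

For (f), let $r\le r_0/9$ and choose a maximal family of disjoint cells $Q(x_j,r)$. By \eqref{eq:slow}, two intersecting cells of radius at most $r_0$ have ellipsoids which agree up to a factor $4$. Hence the cells $Q(x_j,5r)$ cover $\Omega$. Comparing volumes, each $Q(x_j,8r)$ meets fewer than $d$ others, with $d$ absolute, so $d$ colours suffice. In the linear coordinates attached to $E_{x_j}$, take fixed radial Gevrey cutoffs $\tilde\chi_j$ and $\chi_j^0$, the latter equal to $1$ on $Q(x_j,5r)$ and supported inside $Q(x_j,6r)$. Then put $\chi_j=\chi_j^0\big(\sum_i(\chi_i^0)^2\big)^{-1/2}$. The isotropic case is the same argument with $v=0$.
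\end{proof}

\end{document}
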